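\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Ls}{{\mathfrak s}}
\newcommand{\Lz}{{\mathfrak z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\on}{\operatorname}

\begin{document}
\title[Invariant distributions for symmetric pairs]{Invariant distributions for symmetric pairs: integrability and density}
\author{Claude}
\date{Autonomous unpublished manuscript}

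\begin{abstract}
Let $X$ be a symmetric space over a local field of characteristic zero which is nice in the sense of Sekiguchi. We prove that relative characters on $X$ are locally integrable, and that regular semisimple orbital integrals are dense in the invariant distributions. We find the optimal integrability exponent on the tangent spaces, and compute it for all complex symmetric pairs by an analytic version of the nearby cycle construction.
\end{abstract}
\maketitle

\section{Introduction}

Invariant harmonic analysis on a reductive group over a local field of characteristic zero rests on two theorems. Characters are locally integrable functions \cite{HC1,HC2}, and regular semisimple orbital integrals are dense in the invariant distributions \cite{HC2,B}. For symmetric spaces both statements can fail \cite{S,RR}, and the problem is to find the spaces for which they hold.

The natural candidates come from the work of Sekiguchi \cite{S}. A symmetric pair is called \emph{nice} if, over the algebraic closure, the multiplicities of its restricted roots satisfy $m_\alpha+m_{2\alpha}\leq 2$; see \cite{LS}. Groups, Galois pairs and all forms of split pairs are nice. So are all forms of $GL_{2n}/GL_n\times GL_n$, of $SO_{2n+2}/SO_{n+2}\times SO_n$ and of $E_6/A_5\times A_1$. In this paper we prove both theorems for all nice pairs.

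On the tangent space of a real nice pair, Sekiguchi showed that no nonzero invariant eigendistribution has singular support. Galina and Laurent \cite{GL} proved that the invariant eigendistributions there are locally integrable; see also \cite{Hk}. Over $p$-adic fields, Rader and Rallis \cite{RR} obtained a germ expansion of relative characters at the base point. Local integrability was proved for Galois pairs by Hakim \cite{Ha}. The pairs of the Guo--Jacquet trace formula were studied in \cite{Gu,Z,XH}, where integrability and density results are obtained for them. To our knowledge, $p$-adic integrability, real integrability on the symmetric space itself, and density were open for general nice pairs.

Let $F$ be a local field of characteristic zero and $G$ a connected reductive $F$-group with an involution $\theta$. Put $K=G^\theta$, write $\Lg=\Lg_0\oplus\Lg_1$ for the eigenspace decomposition, and let $\cN_1\subset\Lg_1$ be the nilpotent cone. We realise $G/K$ as the identity component $X$ of $\{g\mid\theta(g)=g^{-1}\}$, on which $K$ acts by conjugation. Fix an open subgroup $\Gamma\subset K(F)$ of finite index. \emph{Invariant} means $\Gamma$-invariant, so twists by characters of finite order are allowed. We call an invariant distribution on $\Lg_1$ \emph{bounded} if the $K$-invariant polynomials are bounded on its support.

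\begin{theorem}\label{thm-intro}
Suppose that $(G,K)$ is nice. There is an $r>1$ such that the following distributions are functions in $L^r_{\rm loc}$:
\begin{enumerate}
\item[(i)] the relative characters on $X(F)$ of representations of finite length and, for $F$ archimedean, all invariant eigendistributions on $X(F)$;
\item[(ii)] the Fourier transforms of bounded invariant distributions on $\Lg_1$.
\end{enumerate}
Moreover, a test function on $X(F)$ or on $\Lg_1$ whose regular semisimple orbital integrals vanish is annihilated by every invariant distribution.
\end{theorem}

Theorem~\ref{thm-main} gives a criterion that applies to an arbitrary symmetric pair, with an explicit exponent which is optimal on the tangent spaces. Theorem~\ref{thm-formula} computes this exponent over $\bC$ from the characters of the little Weyl group. Over $\bC$ the criterion holds exactly for the nice pairs. Where the criterion fails, we make no claim about density or about individual relative characters.

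The computation in \S\ref{ssec-degree} is motivated by T.~Xue's classification of character sheaves for spin groups \cite{X}, which uses the nearby cycle construction of \cite{GVX}. Character sheaves are Fourier transforms of equivariant sheaves on $\cN_1$. The basic ones arise by degenerating semisimple orbits to $\cN_1$, and are governed by Hecke algebras with parameters $\pm1$. There is a similar picture for distributions. Near every semisimple point, a relative character is a combination of Fourier transforms of invariant distributions on a nilpotent cone. The most singular of these comes from a limit of semisimple orbits. Its degree is computed by Dunkl operators with parameters in $\frac12\mathbb Z$, whose monodromy is such a Hecke algebra. No theorem of \cite{X,GVX} is used in the proofs.

Several other ideas are borrowed. Scaling along slices to nilpotent orbits goes back to \cite{HC1,S,GL}, and its use for distributions whose Fourier transform also has nilpotent support appears in \cite{AG,A,LXY}. For groups, integrability exponents were found in \cite{GGH}, and a short proof of integrability from local expansions is given in \cite{T}. Our local expansions follow \cite{Ho,HC2,RR} in the $p$-adic case and are related to those of \cite{BV} in the real case. The passage from integrability to density through the Fourier transform is modelled on \cite{HC2}.

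Section~\ref{sec-prelim} treats slices and defines admissible distributions. In Section~\ref{sec-nearby} we construct the nearby cycle measure and compute its degree. Section~\ref{sec-main} states the main theorem and its corollaries, and Section~\ref{sec-proof} proves them.

\section{Preliminaries and notations}\label{sec-prelim}

We regard $\bC$-groups as $\bR$-groups, except in \S\ref{ssec-degree}. Thus $F$ is $\bR$ or $p$-adic. We write $X$, $\Lg_1$, $\cN_1$ also for the sets of $F$-points, and $Y$ denotes either $X$ or $\Lg_1$. When $Y=\Lg_1$ we allow $G$ to be disconnected. Distributions are understood as generalised functions. Fix a nondegenerate symmetric form $B$ on $\Lg$, invariant under $G$ and $\theta$. Together with an additive character $\psi$ it defines the Fourier transform $u\mapsto\hat u$ on $\Lg_1$. Let $p=(p_1,\dots,p_q)$ be homogeneous generators of $F[\Lg_1]^K$, so that $\cN_1=p^{-1}(0)$.

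Let $S\subset Y$ be a submanifold such that $\Gamma\times S\to Y$ is a submersion. An invariant distribution $u$ pulls back to $1\boxtimes u|_S$ for a unique distribution $u|_S$ on $S$. Near a point of $S$, the distribution $u$ vanishes, or is in $L^r$, if and only if the same holds for $u|_S$.

\subsection{Nilpotent orbits}
Embed $e\in\cN_1$ in an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\Lg_0$ and $f\in\Lg_1$, see \cite{KR}. Let $\lambda$ be the cocharacter of $K$ defined by $h$. Let $-n_1,-n_2,\dots\leq0$ be the eigenvalues of $\on{ad}h$ on the centraliser $\Lg_1^f$. We define
\begin{equation}\label{eqn-d}
d(e)=\sum_i\Big(1+\frac{n_i}2\Big),\qquad d=d(\Lg_1)=\min_{e\in\cN_1}d(e),
\end{equation}
and $m=m(\Lg_1)=\dim\Lg_1-d$. Since $d(0)=\dim\Lg_1$, we have $m\geq0$.

Let $t\in F^\times$ satisfy $|t|<1$. Replacing $t$ by a power, we may assume that every $F$-cocharacter of $K$ sends $t$ into $\Gamma$. Put $(\delta u)(y)=u(t^2y)$.

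Let $S_e=e+\Lg_1^f$. The map $\rho=t^2\on{Ad}\lambda(t)^{-1}$ preserves $S_e$ and contracts it linearly to $e$, with eigenvalues $t^{2+n_i}$. It multiplies volumes on $S_e$ by $|t|^{2d(e)}$. The map $\Gamma\times S_e\to\Lg_1$ is a submersion, and each nilpotent $y\in S_e-\{e\}$ satisfies $\dim Ky>\dim Ke$. For invariant $u$ we have
\begin{equation}\label{eqn-slice}
(\delta u)|_{S_e}=u|_{S_e}\circ\rho .
\end{equation}

Let $J(\Lg_1)$ be the set of distributions supported on $\cN_1$ which are $\Gamma$-invariant and $\delta$-finite for some choice of $\Gamma$ and $t$.

\begin{lemma}\label{lem-nilp}
{\rm (i)} Every eigenvalue of $\delta$ on the invariant distributions supported on $\cN_1$ has absolute value at least $|t|^{-2d}$.

{\rm (ii)} Let $F=\bR$. The invariant distributions supported on $\cN_1$ whose order near $0$ is at most a given number form a finite dimensional subspace of $J(\Lg_1)$.
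\end{lemma}
\begin{proof}
Let $u$ be an eigenvector, and choose $e$ in its support with $\dim Ke$ maximal. Then $u|_{S_e}$ is nonzero and supported at $e$. On distributions supported at $e$, the eigenvalues of composition with $\rho$ have the form $|t|^{-2d(e)}\prod_i t^{-j_i(2+n_i)}$ with $j_i\geq0$. This proves (i).

For (ii), filter by supports. There are finitely many nilpotent $\Gamma$-orbits, and each one comes arbitrarily close to $0$. The orbit of $e$ therefore contributes a space of distributions on $S_e$ of bounded order supported at $e$, which is finite dimensional. The whole space is $\delta$-stable.
\end{proof}

\begin{lemma}\label{lem-scaling}
Let $\Lg_1\neq0$ and $1\leq r<\infty$. Let $\cW$ be a finite dimensional $\delta$-stable space of invariant functions in $L^r_{\rm loc}(\Lg_1-\cN_1)$. If the spectral radius of $\delta$ on $\cW$ is less than $|t|^{-2d/r}$, then $\cW\subset L^r_{\rm loc}(\Lg_1)$.
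\end{lemma}
\begin{proof}
We show that each $u\in\cW$ is in $L^r$ near $e\in\cN_1$, by descending induction on $\dim Ke$. By induction, all elements of $\cW$ restrict to $L^r_{\rm loc}(S_e-\{e\})$. Choose a compact neighbourhood $U$ of $e$ in $S_e$ with $\rho U\subset U$. The set $A=U-\rho U$ is relatively compact in $S_e-\{e\}$. By \eqref{eqn-slice},
\begin{equation}\label{eqn-series}
\int_U|u|^r=\sum_{n\geq0}|t|^{2nd(e)}\int_A|\delta^nu|^r ,
\end{equation}
and the series converges by the hypothesis on the spectral radius.
\end{proof}

\subsection{Semisimple elements}\label{ssec-ss}
Let $x\in Y$ be semisimple. Its centraliser $\Lg^x$ is $\theta$-stable. Write $\Lg^x=\Lz\oplus\Ls$, with $\Lz$ central and $\Ls$ semisimple. We call $\Ls_1=\Ls\cap\Lg_1$ a \emph{descendant} of $Y$.

For $y\in\Lg_1^x$ put $j(y)=x\exp y$ if $Y=X$, and $j(y)=x+y$ if $Y=\Lg_1$. On a small invariant neighbourhood $\Omega$ of $0$ in $\Lg_1^x$ we have $\Lg^{j(y)}=(\Lg^x)^y$, and $\Gamma\times j(\Omega)\to Y$ is a submersion. In particular, descendants of descendants of $Y$ are descendants of $Y$. For invariant $u$ we write $u_x$ for the resulting distribution on $\Omega$. It is invariant under the stabiliser $\Gamma_x$.

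By the Jordan decomposition, every point of $Y$ is $j(e)$ for some semisimple $x$ and some nilpotent $e\in\Lg_1^x$. Applying powers of $\lambda(t)$, we see that $x$ lies in the closure of its $\Gamma$-orbit.

We identify covectors on $\Lg_1$ with elements of $\Lg_1$ using $B$. We identify covectors on $X$ with elements of $\Lg$ using $B$ and the moment map of the action $g\cdot y=gy\theta(g)^{-1}$. So we may speak of nilpotent covectors. A covector at $y\in X$ kills the tangent space of the $K$-orbit exactly when it corresponds to some $\xi\in\Lg_1^y$, and it is then given by $yZ\mapsto\frac12B(\xi,Z)$. Since $B(\xi,[y,\cdot\,])=0$ whenever $[y,\xi]=0$, we obtain the following for both choices of $Y$, and also for complex $y$ near $0$ when $F=\bR$:
\begin{equation}\label{eqn-covector}
\parbox{0.85\textwidth}{the covectors at $j(y)$ which kill the $K$-orbit are the $\xi\in\Lg_1^x$ with $[y,\xi]=0$, and $j^*\xi$ is a nonzero multiple of $\xi$.}
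\end{equation}

\subsection{Admissible distributions}
For $F=\bR$ we fix differential operators $z_1,\dots,z_q$ on $Y$. If $Y=\Lg_1$, they are defined by $z_i\hat u=\widehat{p_iu}$. If $Y=X$, they are standard generators of the centre of $U(\Lg_\bC)$, and $q$ denotes their number. In both cases the common zeros of their symbols are the nilpotent covectors.

\begin{definition}
Let $\Theta$ be an invariant distribution on $Y$. For $F$ $p$-adic, $\Theta$ is \emph{admissible} if its wave front set, in the sense of \cite{He}, consists of nilpotent covectors. For $F=\bR$, it is \emph{admissible} if it is the push-forward of an invariant distribution $\widetilde\Theta$ on $Y\times\bC^q$ which has compact support in the variable $c\in\bC^q$ and satisfies $z_i\widetilde\Theta=c_i\widetilde\Theta$ for all $i$.
\end{definition}

For $F=\bR$, an invariant distribution which is finite under the $z_i$ is admissible, with $\widetilde\Theta$ supported at finitely many values of $c$. This includes all invariant eigendistributions.

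Let $\pi$ be a smooth admissible representation of $G(F)$ of finite length, taken to be Casselman--Wallach if $F=\bR$. Let $\xi_1$ be a $\Gamma$-invariant functional on $\pi$ and $\xi_2$ a $K(F)$-invariant functional on its contragredient. The \emph{relative character} $\phi\mapsto\xi_1(\pi(\phi)\xi_2)$ is an invariant distribution on $G(F)/K(F)$, which is open and closed in $X$. It is admissible. For $F=\bR$ this was just explained. For $F$ $p$-adic it follows from the theorem of \cite{AGS} that a distribution on $G(F)$ which is finite under the Bernstein centre has nilpotent wave front set at every point.

\begin{lemma}\label{lem-bounded}
A bounded invariant distribution $u$ on $\Lg_1$ is tempered, and $\hat u$ is admissible.
\end{lemma}
\begin{proof}
Let $F$ be $p$-adic and $\phi$ a test function. Up to sign, the Fourier transform of $\phi\hat u$ is supported within bounded distance of the support of $u$. This set has bounded intersection with any closed cone that meets $\cN_1$ only in $0$.

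Let $F=\bR$, and suppose that $u$ is supported in $C=\{|p|\leq R\}$. Every orbit closure contains a minimal vector, and $p$ is proper on the minimal vectors \cite{RS}. So every $y\in C$ can be moved into a fixed open ball by some $\gamma\in\Gamma$. The infimum of $\|\gamma\|+\|\gamma^{-1}\|$ over such $\gamma$ is a locally bounded semialgebraic function on $C$, so it has polynomial growth. Thus $u$ has bounded order, with constants of polynomial growth, on balls around the points $y\in C$ whose radii are a fixed negative power of $2+|y|$. Hence $u$ is tempered. We define $\widetilde\Theta$ by letting its value on a test function $\phi(c)$ be the Fourier transform of $(\phi\circ p)u$.
\end{proof}

\section{Nearby cycle measures}\label{sec-nearby}

In this section $\Lg$ is semisimple and $\Lg_1\neq0$.

\subsection{The construction}
Put $\nu(y)=\max_i|p_i(y)|^{1/\deg p_i}$. By Lemma~\ref{lem-scaling}, the function $\nu^{-s}$ is locally integrable for $0<s<d$. By \eqref{eqn-series}, the function $\nu^{-d}$ is not integrable near any $e$ with $d(e)=d$. Hence the integral $c_s$ of $\nu^{-s}$ over the closed unit ball tends to infinity as $s\uparrow d$.

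The measures $c_s^{-1}\nu^{-s}$ are homogeneous and give mass $1$ to the unit ball. They therefore have a nonzero weak limit $\mu$ along some sequence $s\uparrow d$. We call $\mu$ a \emph{nearby cycle measure}. It is positive, $K(F)$-invariant and supported on $\cN_1$, and
\begin{equation}\label{eqn-homog}
\mu(ay)=|a|^{-d}\mu(y),\qquad\hat\mu(ay)=|a|^{-m}\hat\mu(y)\qquad(a\in F^\times).
\end{equation}

\begin{proposition}\label{prop-sharp}
If $m>0$ and $r\geq\max(1,d/m)$, then $\hat\mu\notin L^r_{\rm loc}(\Lg_1)$.
\end{proposition}
\begin{proof}
Choose $e$ in the support of $\mu$ with $\dim Ke$ maximal. Then $\mu|_{S_e}$ is a point mass, so $d(e)=d$ by \eqref{eqn-slice}. In particular $e\neq0$. Suppose that $\hat\mu\in L^r_{\rm loc}$. By \eqref{eqn-homog}, the series \eqref{eqn-series} for $\hat\mu$ has ratio $|t|^{2(d-rm)}\geq1$. Hence $\hat\mu|_{S_e}=0$, and $\hat\mu$ vanishes on $F^\times U$ for some neighbourhood $U$ of $e$.

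Take a test function $\phi\geq0$ supported in $U$ with $\mu(\phi)>0$, and put $\phi_a(y)=\phi(y)\psi(aB(y,y)/2)$. Since $B(y,y)$ vanishes on $\cN_1$, we have $\mu(\phi_a)=\mu(\phi)$. Let $|a|\to\infty$. By non-stationary phase, $\hat\phi_a$ is the sum of a function supported in $\pm aU$ and a function tending to $0$ in the Schwartz space. The second term is eventually zero if $F$ is $p$-adic. So $\mu(\phi_a)\to0$, a contradiction.
\end{proof}

\subsection{The degree}\label{ssec-degree}
In this subsection the pair is complex and $K$ is replaced by $K^0$. Dimensions, and the numbers \eqref{eqn-d}, are taken over $\bC$. Restriction of scalars to $\bR$ doubles both $d$ and $m$.

Let $\fa\subset\Lg_1$ be a Cartan subspace, $\ell=\dim\fa$, and $W$ the little Weyl group. For a reflection $s\in W$, let $2k_s$ be the sum of the multiplicities of the positive restricted roots whose reflection is $s$. Then $\dim\Lg_1=\ell+2\sum_sk_s$. For $\chi\in\on{Irr}W$, let $b_\chi$ be the least degree in which $\chi$ occurs in $\bC[\fa]$.

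\begin{theorem}\label{thm-formula}
We have
\[
d(\Lg_1)=\min_{\chi\in\on{Irr}W}(b_\chi+\kappa_\chi),\qquad\text{where }\ \kappa_\chi=\ell+\sum_sk_s\Big(1+\frac{\chi(s)}{\chi(1)}\Big).
\]
\end{theorem}
\begin{proof}
Let $H$ be the rational Cherednik algebra generated by $\bC[\fa]$, $W$ and the Dunkl operators
$T_v=\partial_v+\sum_sk_s\alpha_s(v)\alpha_s^{-1}(1-s)$.
Let $\ee\in\bC[W]$ be the trivial idempotent, and let $D$ be the Weyl algebra of $\Lg_1$. We use the theorem of \cite{BLNS} that the action of $D^K$ on $\bC[\Lg_1]^K=\bC[\fa]^W$ defines a surjection $\on{rad}:D^K\to\ee H\ee$. It takes the Euler field $E$ to the Euler field of $\fa$. In dual bases, the latter is the element
\begin{equation}\label{eqn-euler}
E=\sum_iT_ix_i-\ell-\sum_sk_s(1+s)
\end{equation}
of $H$. Thus $E$ acts by $-\kappa_\chi$ on any vector of type $\chi$ which is killed by $\fa^*$.

Form $\mu$ using complex generators $p_i$. Then $\mu(ay)=(a\bar a)^{-d}\mu(y)$ for $a\in\bC^\times$. Letting $D$ act by holomorphic operators, we get $E\mu=-d\mu$ and $p_i\mu=0$. By the chain rule, an operator in the kernel of $\on{rad}$ kills every smooth function of $p$. The measure $\mu$ is a limit of such functions. Hence $D^K\mu$ is an $\ee H\ee$-module.

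In the $H$-module $H\ee\otimes_{\ee H\ee}D^K\mu$, the space $\bC[\fa](\ee\otimes\mu)$ is a nonzero graded quotient of the coinvariant algebra. Let $n$ be its top degree and $\chi$ a constituent in that degree. Then $-d+n=-\kappa_\chi$ and $n\geq b_\chi$. So $d\geq b_\chi+\kappa_\chi$.

Conversely, fix $\chi$. Let $L=H\otimes_{\bC[\fa]\rtimes W}\chi$, where $\fa^*$ kills $\chi$. There is a nonzero $v\in\ee L$ with $Ev=-(b_\chi+\kappa_\chi)v$, and it is killed by powers of the $p_i$. The $K$-invariants of $(D/D\Lg_0)\otimes_{D^K}\ee L$ are $\ee L$. So $v$ generates a nonzero $K$-equivariant $D$-module supported on $\cN_1$.

Let $Ke$ be open in its support. Near $Ke$, filter this module by the order of normal derivatives, using Kashiwara's lemma. The leading term of $v$ is a nonzero invariant section of a vector bundle on $Ke$, so it is nonzero at $e$. The vector field $y\mapsto y-\frac12[h,y]$ acts on $v$ as $E$ does. It is tangent to $Ke$, vanishes at $e$, and has eigenvalues $1+n_i/2$ on the normal space. Its eigenvalues on the fibres at $e$ of the graded pieces are therefore $-\sum_i(1+j_i)(1+n_i/2)$ with $j_i\geq0$. This gives $b_\chi+\kappa_\chi\geq d(e)\geq d$.
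\end{proof}

For example, $d=\min(2,\dim\Lg_1)$ in rank one. For $(\mathfrak{sl}_3,\mathfrak{so}_3)$ and for the split pair of type $G_2$ we get $d=9/2$ and $d=6$, both from the reflection representation. The next corollary is a quantitative form of an inequality of Sekiguchi \cite{S}, and its proof needs no classification.

\begin{corollary}\label{cor-nice}
If the pair is nice, then $d\geq(\dim\Lg_1+\ell)/2$. In particular $d>m$.
\end{corollary}
\begin{proof}
First take the pair $(\mathfrak h\oplus\mathfrak h,\mathfrak h)$, where $\mathfrak h$ has Weyl group $W'$. Here all $k_s=1$. Also $2d(e)=\dim\mathfrak h+\dim\mathfrak h^e$, so $d$ is the rank plus the number of reflections. Theorem~\ref{thm-formula} gives
\begin{equation}\label{eqn-group}
b_{\chi'}+\sum_{s\in W'}\chi'(s)/\chi'(1)\geq0\qquad(\chi'\in\on{Irr}W'),
\end{equation}
where $s$ runs over the reflections.

Now let $\Sigma$ be a union of conjugacy classes of reflections in $W$. It generates a Weyl group $W'$. The reflections of $W'$ are exactly the elements of $\Sigma$, since some linear character of $W$ is $1$ on $\Sigma$ and $-1$ on the other reflections. Each constituent $\chi'$ of $\chi|_{W'}$ has $b_{\chi'}\leq b_\chi$. Averaging \eqref{eqn-group} over the constituents gives $b_\chi+\sum_{s\in\Sigma}\chi(s)/\chi(1)\geq0$.

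For a nice pair $k_s\in\{\frac12,1\}$. Take the mean of the last inequality for the set of all reflections and for $\{s\mid k_s=1\}$. We get $b_\chi+\kappa_\chi\geq\ell+\sum_sk_s=(\dim\Lg_1+\ell)/2$.
\end{proof}

\section{Integrability and density}\label{sec-main}

We return to an arbitrary symmetric pair over $F$, with $Y=X$ or $Y=\Lg_1$.

\begin{proposition}\label{prop-expansion}
Let $\Theta$ be admissible on $Y$ and let $x\in Y$ be semisimple. Near $0\in\Lg_1^x=\Lz_1\oplus\Ls_1$, the distribution $\Theta_x$ is a finite sum
\[
\Theta_x=\sum_if_i\cdot(1\boxtimes\hat\mu_i),\qquad\mu_i\in J(\Ls_1).
\]
The functions $f_i$ are analytic if $F=\bR$, and constant if $F$ is $p$-adic.
\end{proposition}

We define
\[
r_Y=\min_{\Ls_1}\ d(\Ls_1)/m(\Ls_1),
\]
where $\Ls_1$ runs over the descendants of $Y$ and the ratio is $\infty$ if $m(\Ls_1)=0$. Only finitely many values occur.

\begin{theorem}\label{thm-main}
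{\rm (i)} If $1\leq r<r_Y$, then every admissible distribution on $Y$ is a function in $L^r_{\rm loc}(Y)$.

{\rm (ii)} If $\max(1,r_Y)\leq r<\infty$, then some descendant of $Y$ carries an admissible distribution which is not in $L^r_{\rm loc}$.
\end{theorem}

In particular, when $r_Y>1$ an admissible distribution is determined by its restriction to the regular semisimple set.

\begin{corollary}\label{cor-density}
Suppose that $r_Y>1$. A test function on $Y$ whose integrals over all regular semisimple $\Gamma$-orbits vanish is annihilated by every invariant distribution.
\end{corollary}

\begin{corollary}\label{cor-final}
If $(G,K)$ is nice, then $r_Y>1$, and Theorem~\ref{thm-intro} holds for every $1<r<r_Y$. For a complex pair, $r_Y>1$ if and only if the pair is nice.
\end{corollary}

\section{Proof of the main theorem and corollaries}\label{sec-proof}

In the next two subsections we prove Proposition~\ref{prop-expansion}. There we put $V=\Lg_1^x$, we write $\cN$ for its nilpotent cone, and $K_x$ denotes the identity component of the stabiliser of $x$.

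\subsection{Local expansions over $p$-adic fields}
Let $A$ be a maximal split torus of $K_x$, and let $\mathcal K$ be a special parahoric subgroup of $K_x(F)$ attached to its apartment. Choose a lattice $\Lambda\subset V$ stable under the Bruhat--Tits group scheme of $\mathcal K$. Then $\Lambda$ is $\mathcal K$-stable and graded by the weights of $A$. Let $|\cdot|$ be the norm with unit ball $\Lambda$. Write $\phi\sim\phi'$ if all $\Gamma_x$-invariant distributions agree on $\phi$ and $\phi'$. The following is Howe's descent argument; compare \cite{Ho,RR}.

\begin{lemma}\label{lem-howe}
There are $\varepsilon,R>0$ with the following property. If $|\xi|>R$ and $\on{dist}(\xi,\cN)\leq\varepsilon|\xi|$, then $1_{\xi+\Lambda}$ is equivalent to a linear combination of functions $1_{\eta+\Lambda}$ with $|\eta|<|\xi|$.
\end{lemma}
\begin{proof}
By compactness we may fix $e\in\cN$ of norm $1$ and assume that $\xi=a(e+\epsilon)$, with $|a|$ large and $|\epsilon|$ small. The cocharacter $\lambda$ of $e$ defines a filtration of $V$ with $e\in V_{\geq2}$ and $V_{\geq1}\subset[\Lg_0^x,e]$. By the Iwasawa decomposition, the same filtration is defined by a $\mathcal K$-conjugate $\lambda'$ of a cocharacter of $A$. The lattice $\Lambda$ is graded by $\lambda'$.

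Put $\gamma=\lambda'(t)\in\Gamma_x$ and $\Lambda_1=\gamma^{-1}\Lambda\cap V_{\geq1}$. Then $|\gamma e|<1$ and $\gamma(\Lambda+\Lambda_1)\supset\Lambda$. Choose a lattice $\mathfrak l\subset\Lg_0^x$ with $[\mathfrak l,e]\supset\Lambda_1$. For $|a|$ large and $|\epsilon|$ small, each $\exp(a^{-1}Z)$ with $Z\in\mathfrak l$ lies in $\Gamma_x$ and carries $\xi+\Lambda$ to $\xi+[Z,e]+\Lambda$. So for a constant $c$,
\[
1_{\xi+\Lambda}\sim c\,1_{\xi+\Lambda+\Lambda_1}\sim c\,1_{\gamma\xi+\gamma(\Lambda+\Lambda_1)} .
\]
The last function is $\Lambda$-periodic and is supported on vectors of norm less than $|a|=|\xi|$.
\end{proof}

Let $T$ be the extension by zero of $\Theta_x$ from an open and closed invariant neighbourhood of $0$. By \eqref{eqn-covector} and the behaviour of wave front sets under submersions \cite{He}, the wave front set of $T$ at $0$ lies in $\cN$.

Let $\varpi$ be a uniformiser. Put $T_n(y)=T(\varpi^ny)$ and $\tau_n(\xi)=\hat T_n(1_{\xi+\Lambda})$. Up to a constant, $\tau_n$ is the Fourier transform of the restriction of $T_n$ to the lattice dual to $\Lambda$. Let $C=\{\xi\mid\on{dist}(\xi,\cN)>\varepsilon|\xi|\}$, and assume that $R\geq1/\varepsilon$.

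By the condition on the wave front set, some $\tau_n$ vanishes on $C\cap\{|\xi|>R_n\}$ for some $R_n$. Up to a constant,
\[
\tau_{n+1}(\xi)=\sum_{\eta\in\Lambda/\varpi\Lambda}\tau_n(\varpi^{-1}(\xi+\eta)).
\]
So we may take $R_{n+1}=\max(|\varpi|R_n,R)$, and hence $R_n=R$ for large $n$. By Lemma~\ref{lem-howe} and induction on $|\xi|$, a linear combination of these $\tau_n$ is determined by its values on the finite set $\{|\xi|\leq R\}/\Lambda$. Thus the $\tau_n$ are linearly dependent, and the germ of $T$ at $0$ is finite under dilation by $\varpi$.

The resulting recurrence extends this germ to a unique dilation-finite distribution $T'$ on $V$. By uniqueness, $T'$ is invariant. Its dilates span a finite dimensional space $\cW$, whose elements have nilpotent wave front set at $0$.

Let $C'$ be a closed cone meeting $\cN$ only in $0$. There are a lattice $\Lambda'$ and a number $R'$ such that $\hat u(1_{\xi+\Lambda'})=0$ for all $u\in\cW$ and all $\xi\in C'$ with $|\xi|>R'$. Dilation is invertible on $\cW$, so the same holds with $\varpi^n\Lambda'$ and $|\varpi|^nR'$ for every $n$. Hence $\hat T'$ is supported on $\cN\subset\Ls_1$. This proves Proposition~\ref{prop-expansion} for $F$ $p$-adic.

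\subsection{Local expansions over $\bR$}
By a partition of unity in $c$, it suffices to work near one point $c_0\in\bC^q$. Let $T$ be the germ at $(0,c_0)$ of the restriction of $\widetilde\Theta$ to $\Omega\times\bC^q$. Let $\cO$ be the ring of holomorphic germs on $V_\bC\times\bC^q$ at that point, with maximal ideal $\fm$, and let $\cO_c$ be the subring of germs depending only on $c$. Let $\cD$ be the ring of differential operators along $V$ with coefficients in $\cO$. Let $I\subset\cD$ be the annihilator of $T$. A superscript $\natural$ denotes invariants under a compact form of $K_x(\bC)$. We put $M=\cD^\natural T$.

\begin{lemma}\label{lem-finite}
The $\cO^\natural$-module $M$ is finitely generated.
\end{lemma}
\begin{proof}
Choose a submanifold $K'\subset\Gamma$ through $1$ whose tangent space is complementary to $\Lg_0^x$. Then $K'\times\Omega$ is a chart of $Y$ at $x$, in which $\widetilde\Theta$ is constant along $K'$. Dropping the $K'$-derivatives from $z_i-c_i$ and restricting to $\Omega$ gives elements of $I$. The vector fields of $\Lg_0^x$ also lie in $I$. By \eqref{eqn-covector}, every zero $(y,c,\xi)$ of $\on{gr}I$ has $[y,\xi]=0$ and $\xi$ nilpotent.

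The cocharacter of $\xi$ contracts such a pair $(y,\xi)$ to a pair $(y_0,0)$. Hence every bihomogeneous $K_x$-invariant polynomial on $V\times V$ of positive degree in $\xi$ vanishes on the zeros of $\on{gr}I$. By the analytic Nullstellensatz, a power of it lies in $\on{gr}I$. The invariants are finitely generated, so there is an $n_0$ such that all invariant polynomials of degree $n>n_0$ in $\xi$ lie in $\on{gr}I$.

Submodules of finitely generated $\cO$-modules are $\fm$-adically closed. Taylor expansion therefore shows that every invariant symbol of degree $n>n_0$ lies in $\on{gr}I$. Also, $I\cap\cD_{\leq n}$ is stable under $\Lg_0^x$, so its image modulo each power of $\fm$ is $K_x$-stable. By closedness, $I$ is stable under averaging over the compact form.

It follows that an invariant operator of order $n>n_0$ is congruent modulo $I$ to an invariant operator of lower order. So $M=\cD_{\leq n_0}^\natural T$. Finally, $\cO\cdot\cD_{\leq n_0}^\natural$ is generated over $\cO$ by finitely many invariant operators. Averaging the coefficients shows that they generate $\cD_{\leq n_0}^\natural$ over $\cO^\natural$.
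\end{proof}

Let $\mathbf T$ be a column of generators of $M$, and let $E\in\cD^\natural$ be the Euler field of $V$. Then $E\mathbf T=A\mathbf T$ for a matrix $A=\sum_{i\geq0}A_i$ over $\cO^\natural$, where $A_i$ is homogeneous of degree $i$ in $y$. Let $\sigma$ be the spectrum of $A_0(c_0)$.

\begin{lemma}\label{lem-normal}
There is a column $\Psi$ of generators of $M$ with $E\Psi=L\Psi$, where $L$ is a matrix over $\cO_c$.
\end{lemma}
\begin{proof}
On row vectors over $\cO^\natural$ put $\nabla P=EP+PA$, so that $E(P\mathbf T)=(\nabla P)\mathbf T$. Choose a positive integer $k$ larger than the diameter of $\sigma$. The rows modulo order $k$ in $y$ form a finite free $\cO_c$-module on which $\nabla$ acts linearly. By Hensel's lemma, it has a $\nabla$-stable direct summand whose fibre at $c_0$ is the sum of the generalised eigenspaces for $\sigma$. This summand surjects onto the rows modulo order $1$.

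A basis of the summand gives a matrix $P_0+\dots+P_{k-1}$ which satisfies $\nabla P=LP$ modulo order $k$. Here $P_0(c_0)$ has a left inverse, and the spectrum of $L(c_0)$ lies in $\sigma$. For $n\geq k$ define $P_n$ by
\[
nP_n+P_nA_0-LP_n=-\sum_{i\geq1}P_{n-i}A_i .
\]
The operator on the left is invertible, and its inverse has norm $O(1/n)$ uniformly for $c$ near $c_0$. Use supremum norms on a small ball where $\sum_i\|A_i\|<\infty$. Then $\|P_n\|\leq Cn^{-1}\max_{i<n}\|P_i\|$, so these norms are bounded and $P=\sum P_n$ converges on a smaller ball. Take $\Psi=P\mathbf T$.
\end{proof}

Let $\partial\in\cD^\natural$ have constant coefficients and be homogeneous of degree $N$. We claim that $\partial\Psi=0$ if $N$ exceeds the diameter of $\sigma$. The entries of $\partial\Psi$ are killed by $\det(E+N-L)$. Let $M_k\subset M$ consist of the elements $P\mathbf T$ with $P$ vanishing to order $k$ in $y$. Then $M/M_k$ is killed by $\prod_{n<k}\det(E-n-A_0)$. These two monic polynomials in $E$ have no common root at $c_0$, so they generate the unit ideal of $\cO_c[E]$. Hence the entries of $\partial\Psi$ lie in $\bigcap_kM_k$. This intersection is zero by Krull's theorem applied to $\cO M$, which proves the claim.

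Extend $\Psi$ to all $y\in V$ by $\Psi(ay,c)=a^{L(c)}\Psi(y,c)$ for $a>0$. Pair it with the test functions of $c$ supported in a fixed small neighbourhood of $c_0$. We obtain tempered distributions on $V$, invariant under the identity component of $K_x(\bR)$. Their Fourier transforms have uniformly bounded order and, by the claim, are supported on $\cN$. By Lemma~\ref{lem-nilp}(ii), they lie in a finite dimensional subspace of $J(V)$.

Thus the entries of $\Psi$ are finite sums $\sum_i\hat\mu_i\boxtimes u_i(c)$ with $\mu_i\in J(V)$. The germ $T$ is a combination of these entries with holomorphic coefficients. Integrating over $c$ against a test function gives a finite sum $\sum f_i\hat\mu_i$ with $f_i$ analytic. Each $\mu_i$ is supported on $\Ls_1$, so $\hat\mu_i$ is a sum of products of polynomials on $\Lz_1$ with Fourier transforms of elements of $J(\Ls_1)$. This completes the proof of Proposition~\ref{prop-expansion}.

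\subsection{Proof of Theorem~\ref{thm-main}}
Part (ii) follows from Proposition~\ref{prop-sharp} and Lemma~\ref{lem-bounded}.

For (i), recall from \S\ref{ssec-ss} that every orbit closure contains a semisimple point. So it is enough to prove integrability near semisimple points. By Proposition~\ref{prop-expansion}, it suffices to show that $\hat u\in L^r_{\rm loc}(\Ls_1)$ for every descendant $\Ls_1$ and every $u\in J(\Ls_1)$. We use induction on $\dim\Ls$. The case $\Ls_1=0$ is trivial.

Let $\cW$ be the finite dimensional span of the $\delta^n\hat u$. Its elements are admissible by Lemma~\ref{lem-bounded}. A non-nilpotent point of $\Ls_1$ has nonzero semisimple part, at which the descendant is smaller. By Proposition~\ref{prop-expansion} and induction, each $w\in\cW$ is given off the nilpotent cone by a function $w'$ which is locally in $L^r$ there.

Write $d=d(\Ls_1)$ and $m=m(\Ls_1)$. We have $\delta\hat u=|t|^{-2\dim\Ls_1}\widehat{\delta^{-1}u}$. By Lemma~\ref{lem-nilp}(i), the spectral radius of $\delta$ on $\cW$ is therefore at most $|t|^{-2m}$. Since $rm<d$, Lemma~\ref{lem-scaling} gives $w'\in L^r_{\rm loc}(\Ls_1)$.

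The map $w\mapsto w-w'$ commutes with $\delta$, and its values are invariant distributions with nilpotent support. Since $m<d$, it vanishes by Lemma~\ref{lem-nilp}(i). Thus $w=w'$. \qed

\subsection{Proofs of Corollaries~\ref{cor-density} and~\ref{cor-final}}

\begin{proof}[Proof of Corollary~\ref{cor-density}]
Call a test function $\phi$ \emph{null} if $\int u\phi=0$ for every invariant function $u$ that is locally integrable near the support of $\phi$. By the Weyl integration formula, a function with vanishing regular semisimple orbital integrals is null. We show that $T(\phi)=0$ for $\phi$ null and $T$ invariant.

First let $Y=\Lg_1$. Let $u$ be a locally integrable invariant function on whose support $p$ is bounded. By Lemma~\ref{lem-bounded} applied to $|u|$, the integral $\int u\hat\phi$ converges absolutely. By the same lemma and Theorem~\ref{thm-main}, $\hat u$ is a locally integrable invariant function. Hence
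\begin{equation}\label{eqn-null}
\int u\hat\phi=\int\hat u\phi=0 .
\end{equation}
Put $\chi_n(y)=\chi(p(t^ny))$, where $\chi$ is a test function equal to $1$ near $0$. Replacing $T$ by $\chi_nT$ with $n$ large, we may assume that $T$ is bounded. Its inverse Fourier transform $\check T$ is then tempered and locally integrable. Since $\chi_n\hat\phi\to\hat\phi$ in the Schwartz space, \eqref{eqn-null} with $u=\chi_n\check T$ gives
\[
T(\phi)=\check T(\hat\phi)=\lim_n\int\chi_n\check T\,\hat\phi=0 .
\]

Now let $Y=X$. We use Luna's slice theorem over $F$, see \cite[\S2.3]{AG}. Each point in the image of $X\to(X/\!/K)(F)$ has a neighbourhood whose preimage is a finite disjoint union of open sets $\Gamma\times^{\Gamma_x}\Omega$. Here $x$ is semisimple and $\Omega\subset\Lg_1^x$ is the preimage of a neighbourhood of $0$ in the quotient of $\Lg_1^x$. Multiplication by smooth invariant functions preserves the vanishing of orbital integrals. By a partition of unity on the quotient, we may assume that $\phi$ is supported in one such set.

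Lift $\phi$ to a test density on $\Gamma\times\Omega$, and let $\phi_x$ be its push-forward to $\Omega$. Then $T(\phi)=T|_\Omega(\phi_x)$. Every $\Gamma_x$-invariant function on $\Omega$ is the restriction of an invariant function on $\Gamma\times^{\Gamma_x}\Omega$, so $\phi_x$ is null. After an invariant cut-off, $T|_\Omega$ extends to $\Lg_1^x$. Since $r_{\Lg_1^x}\geq r_X>1$, the first case gives $T|_\Omega(\phi_x)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-final}]
Over the algebraic closure, a semisimple $x\in Y$ lies in a Cartan subspace or in a maximal $\theta$-split torus \cite{KR,R}. The restricted root spaces of $\Lg^x$ are then among those of $\Lg$. So the descendants of a nice pair are nice.

The number $d(e)$ does not change under field extension. Hence $d(\Ls_1)$ is at least its value for the corresponding complex pair. If $\Ls_1\neq0$ has rank $\ell$, Corollary~\ref{cor-nice} gives
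\[
\frac{d(\Ls_1)}{m(\Ls_1)}\geq\frac{\dim\Ls_1+\ell}{\dim\Ls_1-\ell}>1 .
\]
Thus $r_Y>1$. The distributions in Theorem~\ref{thm-intro} are admissible, so that theorem follows from Theorem~\ref{thm-main} and Corollary~\ref{cor-density}.

Finally, suppose that a complex pair is not nice, so that $2k_s\geq3$ for some reflection $s$. A generic small element of the hyperplane of $s$, or its exponential, has a descendant of rank one and of complex dimension $1+2k_s\geq4$. For this descendant $d=2\leq m$ by Theorem~\ref{thm-formula}. Hence $r_Y\leq1$.
\end{proof}

\begin{thebibliography}{BLNS}

\bibitem[A]{A} A. Aizenbud, A partial analog of the integrability theorem for distributions on $p$-adic spaces and applications, Israel J. Math. 193 (2013).

\bibitem[AG]{AG} A. Aizenbud and D. Gourevitch, Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem, Duke Math. J. 149 (2009).

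\bibitem[AGS]{AGS} A. Aizenbud, D. Gourevitch, E. Sayag and A. Kemarsky, $\mathfrak z$-finite distributions on $p$-adic groups, arXiv:1405.2540.

\bibitem[BV]{BV} D. Barbasch and D. Vogan, The local structure of characters, J. Funct. Anal. 37 (1980).

\bibitem[BLNS]{BLNS} G. Bellamy, T. Levasseur, T. Nevins and J. T. Stafford, Quantum Hamiltonian reduction for polar representations, arXiv:2109.11467.

\bibitem[B]{B} A. Bouaziz, Int\'egrales orbitales sur les alg\`ebres de Lie r\'eductives, Invent. Math. 115 (1994); Int\'egrales orbitales sur les groupes de Lie r\'eductifs, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).

\bibitem[GL]{GL} E. Galina and Y. Laurent, $D$-modules and characters of semisimple Lie groups, Duke Math. J. 123 (2004).

\bibitem[GGH]{GGH} I. Glazer, J. Gordon and Y. Hendel, Integrability and singularities of Harish-Chandra characters, preprint, 2023.

\bibitem[GVX]{GVX} M. Grinberg, K. Vilonen and T. Xue, Nearby cycle sheaves for symmetric pairs, Amer. J. Math. 145 (2023).

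\bibitem[Gu]{Gu} J. Guo, Spherical characters on certain $p$-adic symmetric spaces, MPIM preprint, 1998.

\bibitem[Ha]{Ha} J. Hakim, Admissible distributions on $p$-adic symmetric spaces, J. Reine Angew. Math. 455 (1994).

\bibitem[Hk]{Hk} P. Harinck, Regularity of some invariant distributions on nice symmetric pairs, arXiv:1407.0934.

\bibitem[HC1]{HC1} Harish-Chandra, Invariant eigendistributions on a semisimple Lie algebra, Publ. Math. IH\'ES 27 (1965); Invariant eigendistributions on a semisimple Lie group, Trans. Amer. Math. Soc. 119 (1965).

\bibitem[HC2]{HC2} Harish-Chandra, Admissible invariant distributions on reductive $p$-adic groups, University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[He]{He} D. Heifetz, $p$-adic oscillatory integrals and wave front sets, Pacific J. Math. 116 (1985).

\bibitem[Ho]{Ho} R. Howe, The Fourier transform and germs of characters (case of $GL_n$ over a $p$-adic field), Math. Ann. 208 (1974).

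\bibitem[KR]{KR} B. Kostant and S. Rallis, Orbits and representations associated with symmetric spaces, Amer. J. Math. 93 (1971).

\bibitem[LS]{LS} T. Levasseur and J. T. Stafford, Invariant differential operators on the tangent space of some symmetric spaces, Ann. Inst. Fourier 49 (1999).

\bibitem[LXY]{LXY} Y. Li, J. Xiao and J. Yu, Regularity and the Gelfand property for complex symmetric pairs, arXiv:2608.18928.

\bibitem[RR]{RR} C. Rader and S. Rallis, Spherical characters on $p$-adic symmetric spaces, Amer. J. Math. 118 (1996).

\bibitem[R]{R} R. W. Richardson, Orbits, invariants, and representations associated to involutions of reductive groups, Invent. Math. 66 (1982).

\bibitem[RS]{RS} R. W. Richardson and P. Slodowy, Minimum vectors for real reductive algebraic groups, J. London Math. Soc. 42 (1990).

\bibitem[S]{S} J. Sekiguchi, Invariant spherical hyperfunctions on the tangent space of a symmetric space, Adv. Stud. Pure Math. 6 (1985).

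\bibitem[T]{T} C.-C. Tsai, On local integrability results for $p$-adic reductive groups, preprint.

\bibitem[XH]{XH} H. Xue, Orbital integrals on $GL_n\times GL_n\backslash GL_{2n}$, Canad. J. Math. 74 (2022).

\bibitem[X]{X} T. Xue, Character sheaves for symmetric pairs: spin groups, arXiv preprint, November 2021.

\bibitem[Z]{Z} C. Zhang, On the smooth transfer for Guo--Jacquet relative trace formulae, Compos. Math. 151 (2015).

\end{thebibliography}
\end{document}
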